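# Capacity criteria for instantaneously complete Yamabe flows

Claude

*Autonomous unpublished manuscript*

We consider the Yamabe flow on a closed Riemannian manifold of dimension $m\ge3$ from which an arbitrary compact set $K$ has been removed. We prove that $K$ is removable exactly when its Bessel capacity $C_{2,(m+2)/4}$ vanishes, and that an instantaneously complete flow exists exactly when $K$ passes a Wiener test. For $m\ge4$ we also find a necessary and sufficient condition for this flow to be unique. For $m=3$ we obtain a necessary condition and a stronger sufficient one. In every dimension $m\geq 3$, uniqueness holds on complements of submanifolds and on hyperbolic space, which answers two questions of Schulz. It fails for a Cantor set, in contrast with Topping's theorem for surfaces.

# 1. Introduction

A *Yamabe flow* is a smooth family $(g(t))_{t\in[0,T[}$ of Riemannian metrics satisfying
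$$\partial_t g=-\mathrm R_{g}\,g, \tag{1}$$
where $\mathrm R_g$ is the scalar curvature. The equation is due to Hamilton [5], who showed that it is well posed on closed manifolds. On open manifolds the initial metric need not determine the solution. One therefore asks for flows which are *instantaneously complete*, meaning that $g(t)$ is complete for all $t>0$. In dimension two this selects exactly one solution.

**Theorem 1** (Giesen–Topping [4], Topping [21]). *Every connected Riemannian surface, complete or not, is the initial datum of a unique instantaneously complete solution of* (1).

In higher dimensions existence can fail.

**Theorem 2** (Schulz [20]). *Let $N\neq\emptyset$ be a closed $n$-dimensional submanifold of a closed manifold $(M,g_0)$ of dimension $m\ge3$. If $n>\frac{m-2}2$, then $(M\setminus N,g_0)$ admits an instantaneously complete Yamabe flow. Otherwise every Yamabe flow starting from $(M\setminus N,g_0)$ is a restriction of the flow on $M$.*

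Uniqueness in the first case is left open in [20]. On hyperbolic space, Schulz [18, 19] constructed instantaneously complete flows from all conformal initial metrics and proved uniqueness under additional assumptions, such as rotational symmetry. He conjectured in [18] that every such flow satisfies $g(t)\ge m(m-1)t\,g_{\mathbb H}$.

## 1.1. Main result

Throughout, $(M,g_0)$ is closed and connected of dimension $m\ge3$, the set $\emptyset\ne K\subsetneq M$ is compact, and $\Omega=M\setminus K$. Balls are open, and measures are finite and nonnegative. Put
$$\eta=\frac{m-2}4,\qquad p=\frac{m+2}{m-2},\qquad q=\frac{m+2}4,\qquad r_j=2^{1-j}\operatorname{diam}M\quad(j\ge0).$$
Let $\kappa_0=1+\max|\mathrm R_{g_0}|$ and $G=(\kappa_0-\Delta)^{-1}$. For $E\subset M$ define
$$\operatorname{Cap}(E)=\inf\Big\{\int_M f^q : f\ge0,\ Gf\ge1\text{ on }E\Big\}.$$
In charts this is comparable to the Bessel capacity $C_{2,q}$. For a measure $\mu$ and $s>0$ set
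$$\gamma_j(y)=\frac{\operatorname{Cap}(K\cap B(y,r_j))}{r_j^{2\eta}},\qquad a_j(\mu,y)=\frac{\mu(B(y,r_j))}{r_j^{2\eta}},\qquad \mathcal W_s\mu(y)=\sum_j a_j(\mu,y)^s.$$
We call $\mu$ *$s$-admissible* if $\mathcal W_s\mu$ is bounded. A Borel set is *$s$-null* if no $s$-admissible measure charges it. For $s=\frac4{m-2}$, $\frac2{m-2}$ and $\frac2m$, these are the null sets of the Bessel capacities $C_{2,q}$, $C_{1+2/m,\,m/2}$ and $C_{1,(m+2)/2}$ respectively. We consider two conditions.

**(W)** $\sum_j\gamma_j(y)^{2/(m-2)}=\infty$ for every $y\in K$.

**(D$_s$)** $\operatorname{Cap}((K\cap B)\setminus Z)=\operatorname{Cap}(K\cap B)$ for every ball $B$ and every $s$-null set $Z$.

**Theorem 3.** *Consider Yamabe flows on $\Omega$ with initial metric $g_0$.*

(i) *If $\operatorname{Cap}(K)=0$, every such flow agrees with the flow on $M$ as long as both exist. If $\operatorname{Cap}(K)>0$, there is one for which $g(t)/g_0$ is unbounded at every $t>0$.*

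(ii) *If* (W) *holds, an instantaneously complete flow exists for all time. If* (W) *fails, every flow is incomplete at every time.*

(iii) *Assume* (W). *For $m\ge4$, the instantaneously complete flow is unique if and only if* (D$_{2/(m-2)}$) *holds. For $m=3$, condition* (D$_2$) *is necessary and* (D$_{2/3}$) *is sufficient.*

*The existence statement in* (ii) *and the uniqueness statements in* (iii) *hold for every smooth conformal initial metric on $\Omega$.*

Let $\mathcal H^n_\infty$ denote Hausdorff content.

**Corollary 4.** *Let $m\ge3$. Suppose that $\mathcal H^n_\infty(K\cap B(y,r))\ge cr^n$ for some $n>\frac{m-2}2$ and $c>0$, all $y\in K$ and all $r\le r_0$. Then every smooth conformal metric on $\Omega$ is the initial datum of exactly one instantaneously complete Yamabe flow. If the initial metric is complete, there is no other Yamabe flow at all.*

This applies to submanifolds of dimension $n>\frac{m-2}2$, so the flow in Theorem 2 is unique. It also applies to a closed hemisphere in $\mathbb S^m$, whose complement is conformal to hyperbolic space. The flow we construct there satisfies $g(t)\ge m(m-1)t\,g_{\mathbb H}$, so the conjecture from [18] follows. The last assertion of the corollary extends the rigidity of $g_{\mathbb H}$ proved in [19].

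**Example 1.** In a chart, let $K$ be the corner Cantor set whose $k$-th generation consists of $2^{mk}$ cubes of side $k\,2^{-2mk/(m-2)}$. Then (W) holds and (D$_{2/(m-2)}$) fails. Hence $(\Omega,g_0)$ has two different instantaneously complete flows, and the uniqueness in Theorem 1 is false in every dimension $m\ge3$.

*Remark.* We do not know whether (D$_2$) suffices when $m=3$. The proof shows that it is necessary and sufficient among flows which dominate a fixed complete metric on each compact subinterval of $]0,T[$. The gap is critical, since all $s$-null sets have Hausdorff dimension at most $\frac{m-2}2$.

## 1.2. Relation to the singular Yamabe problem

Complete conformal metrics of constant negative scalar curvature on $\Omega$ go back to Loewner and Nirenberg [14]. For submanifolds, existence was settled by Aviles and McOwen [2], and Mazzeo [17] proved uniqueness on the sphere. Condition (W) is due to Labutin.

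**Theorem 5** (Labutin [10]). *If $(M,g_0)$ is the round sphere, then $\Omega$ carries a complete conformal metric of scalar curvature $-1$ if and only if* (W) *holds.*

On the sphere, Karakhanyan [9] characterised the existence of complete scalar-flat metrics by $C_{1+2/m,m/2}(K)=0$. This is the capacity that appears in Theorem 3 (iii). Li and Zhang [13] recently treated positive curvature for closed sets of dimension less than $\frac{m-2}2$. Marcus and Véron [16] gave sufficient conditions for uniqueness of solutions which blow up pointwise at the boundary. Our proofs also give the following elliptic statement, with no exception for $m=3$.

**Corollary 6.** *Theorem 5 holds for every closed $(M,g_0)$ of dimension $m\ge3$. Under* (W)*, the metric is unique if and only if* (D$_{2/(m-2)}$) *holds.*

Several of our tools are borrowed. The stationary estimates in Section 2 adapt to manifolds the Euclidean estimates of Labutin [11] and Marcus–Véron [16], using the test functions of Baras–Pierre [3]. Averaging over rays in Section 3 follows [10]. Inequalities like Lemma 1.2 are studied in [8]. Time integration is classical for fast diffusion [7], and the convexity argument in Section 4.3 is modelled on [15]. The main new steps are Lemmata 4.1 and 5.1.

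## 1.3. Potential-theoretic lemmata

Write $g=U^{1/\eta}g_0$, so that the length element is $U^{1/(2\eta)}ds$. We call a positive function $u$ *complete* if $u^{1/\eta}g_0$ is complete on $\Omega$. After multiplying time by $p(m-1)$, equation (1) becomes
$$\partial_tU^p=LU,\qquad L=\Delta-\tfrac{\eta}{m-1}\mathrm R_{g_0}. \tag{2}$$
We also use $L_0=\Delta-\kappa_0$. For $u\ge0$ we have $L_0u\le Lu\le L_0u+2\kappa_0u$. Note that $q=\eta+1=p\eta$ is the exponent conjugate to $p$. Put
$$\theta(t)=(t/q)^\eta,\qquad \Theta(t)=\int_0^t\theta=\theta(t)^p.$$
If $Lw=w^p$, then $\theta w$ solves (2).

The kernel of $G$ is comparable to $d(x,y)^{2-m}$, its gradient is $O(d(x,y)^{1-m})$, and $\kappa_0\int G\mu=\mu(M)$. Let
$$I\mu(x)=\int d(x,y)^{1-m}d\mu(y),\qquad A_j(x)=B(x,r_j)\setminus B(x,r_{j+1}).$$

We use the following facts from [1, 6]. The first three assertions of (F1) hold for general kernels, and the rest transfer to $M$ by charts.

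- **(F1)** [1, §§2.3, 2.5, 5.1] Cap is countably subadditive and outer regular. It is continuous along increasing unions. A Borel set of positive capacity carries a measure $\mu\ne0$ with $G\mu\in L^p$. Moreover $\operatorname{Cap}(B(x,r))\le Cr^{2\eta}$.
- **(F2)** [1, §3.3, with the Sobolev and Gagliardo–Nirenberg inequalities] Let $E\subset\overline B(z,r)$ be compact, $r\le r_0$ and $\varepsilon>0$. There is $\varphi\in C_c^\infty(B(z,2r))$ with $0\le\varphi\le1$ and $\varphi=1$ near $E$ such that
$$\int\big(|\nabla^2\varphi|+|\nabla\varphi|^2+r^{-1}|\nabla\varphi|+r^{-2}\varphi\big)^q\le C\operatorname{Cap}(E)+\varepsilon.$$
- **(F3)** [1, §4.5] Wolff's inequality gives
$$\int(G\mu)^p\le C\int\mathcal W_{1/\eta}\mu\,d\mu,\qquad \int(I\mu)^{\frac{m+2}m}\le C\int\mathcal W_{2/m}\mu\,d\mu.$$
A Borel set is $s$-null if and only if it carries no $\mu\neq0$ with $\int\mathcal W_s\mu\,d\mu<\infty$. This also gives the identification of null sets in Section 1.1.
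- **(F4)** [1, §5.1] $\mathcal H^n_\infty(E)\le C_n\operatorname{Cap}(E)^{n/(2\eta)}$ for $2\eta<n\le m$.
- **(F5)** [1, §6.3] Outside a set of capacity zero, every $y\in K$ satisfies $\sum_j\gamma_j(y)^{1/\eta}=\infty$ (Kellogg's property). For every measure $\sigma$, the potential $\mathcal W_{1/\eta}\sigma$ is finite outside a set of capacity zero.

For a nonnegative sequence $(b_j)$ let $\hat b_j=\sum_{i\le j}2^{-2\eta(j-i)}b_i$. Then
$$\sum_j\hat b_j^{\,s}\le C_s\sum_j b_j^s\qquad\text{for every }s>0. \tag{3}$$
Finally, put
$$P_E(x)=\sum_j r_j^{2-m}\operatorname{Cap}(E\cap B(x,r_j)).$$
This is subadditive in $E$. For $x\in B(y,r_j)$ with $j\geq1$,
$$P_K(x)\ge c\,r_j^{-2\eta}\gamma_j(y),\qquad G\mu(x)\ge c\,r_j^{-2\eta}a_j(\mu,y). \tag{4}$$

**Lemma 1.1.** *For $0<s<\frac m{m-2}$,*
$$\Big(r_j^{-m}\int_{B(y,r_j)}(G\mu)^s\Big)^{1/s}\le C\,r_j^{-2\eta}\,\hat a_j(\mu,y).$$

*Proof.* We may assume $s\ge1$. By Minkowski's inequality, the part of $\mu$ in $B(y,2r_j)$ contributes at most $Cr_j^{2-m}\mu(B(y,2r_j))$. The potential of the rest is bounded on $B(y,r_j)$ by $C\sum_{i<j}r_i^{2-m}\mu(B(y,r_i))$. □

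**Lemma 1.2.** *Let $\mu=\sum_j\mu_j$, where $\mu_j$ is carried by $A_j(x)$ and $\|G\mu_j\|_p^p\le C_0\,\mu_j(M)$. Then $G((G\mu)^p)(x)\le CC_0\,G\mu(x)$.*

*Proof.* Let $e_j=\|G\mu_j\|_p^p$ and $B_k=B(x,r_k)$. The function $G\mu_j$ is at least $c\,r_j^{2-m}\mu_j(M)$ on $B_j$ and at most $Cr_j^{2-m}\mu_j(M)$ on $B_{j+2}$. Hence $\int_{B_k}(G\mu_j)^p\le C\min\{1,(r_k/r_j)^m\}e_j$, and so
$$r_k^{2-m}\int_{B_k}(G\mu_j)^p\le C2^{-|k-j|}r_j^{2-m}e_j.$$
Minkowski's inequality and Young's convolution inequality give
$$G((G\mu)^p)(x)\le C\sum_k r_k^{2-m}\int_{B_k}(G\mu)^p\le C\sum_jr_j^{2-m}e_j\le CC_0\,G\mu(x).\qquad\square$$

**Lemma 1.3.** *If $f\ge0$, $Gf\ge1$ on $E$ and $Gf(x)\le1-\delta$, then $P_E(x)\le C_\delta\,G(f^q)(x)$.*

*Proof.* If $z\in B(x,r)$ and $d(x,y)\ge\Lambda r\ge 2r$, then $G(z,y)\le(1+C/\Lambda)G(x,y)$. For large $\Lambda=\Lambda(\delta)$ it follows that $G(f1_{B(x,\Lambda r)})\ge\delta/2$ on $E\cap B(x,r)$. Thus
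$$\operatorname{Cap}(E\cap B(x,r))\le(2/\delta)^q\int_{B(x,\Lambda r)}f^q.$$
Multiply by $r^{2-m}$ and sum over $r=r_j$. □

# 2. Capacitary bounds

Differential inequalities are understood in the sense of distributions. A *subsolution* is a continuous $\phi\ge0$ on $\Omega$ with $L\phi\ge\phi^p$. The constants in this section do not depend on $K$.

## 2.1. The stationary equation

**Lemma 2.1.** *If $\phi\ge0$ is continuous on $\Omega$ and $L\phi\ge\phi^p$ on $\{\phi>1\}$, then $\phi\le C(1+P_K)$.*

*Proof.* Let $\Lambda^{p-1}=4\kappa_0$. Then $L_0\phi\ge\frac12\phi^p$ on $\{\phi>\Lambda\}$. So $u=c(\phi-\Lambda)_+$ satisfies $L_0u\ge u^p$ in $\Omega$ for a small $c>0$.

Fix $x\in\Omega$. Cover each of the finitely many nonempty sets $K\cap A_j(x)$ by a bounded number of closed balls of radius $r_j/8$ centred in $A_j(x)$. Let $\varphi_i$ be the functions given by (F2) for the intersections of $K$ with these balls. Their supports have bounded overlap and avoid $x$.

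Put $\zeta=\prod_i(1-\varphi_i)^{2q}$, and let $X$ be the sum of the bracketed expressions in (F2). Testing with $\zeta G_x$, where $G_x=G(x,\cdot)$, gives
$$u(x)+\int u^p\zeta G_x\le\int u\big(G_x|\Delta\zeta|+2|\nabla G_x||\nabla\zeta|\big)\le C\int u\,\zeta^{1/p}X\,G_x.$$
By Young's inequality, $u(x)\le C\int X^qG_x$. Letting $\varepsilon\to0$ in (F2) yields $u(x)\le CP_K(x)$. □

For a measure $\mu$ on $K$ with $G\mu\in L^p$, define
$$\phi_\mu=G\mu-G((G\mu)^p).$$
This function is smooth in $\Omega$ and satisfies $L_0\phi_\mu=(G\mu)^p$ there. Since $\phi_\mu\le G\mu$, its positive part is a subsolution. By (F3), the definition applies to every $s$-admissible measure with $s\le1/\eta$.

**Lemma 2.2.** *Let $0<s\le1/\eta$ and $x\in\Omega$. There are an $s$-null set $Z$ and an $s$-admissible measure $\mu$ on $K$ such that $\phi_\mu(x)\ge cP_{K\setminus Z}(x)$.*

*Proof.* Let $E_j=K\cap A_j(x)$. If $E_j$ is $s$-null, put $Z_j=E_j$ and $\mu_j=0$.

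Otherwise, the $s$-admissible probability measures $\sigma$ carried by $E_j$ form a nonempty convex set. Let $\delta>0$ be the infimum of $\|G\sigma\|_p$ over this set. By the Hahn–Banach theorem there is $f\ge0$ with $\|f\|_q=1$ and $\int Gf\,d\sigma\ge\delta$ for all such $\sigma$. Restrictions of admissible measures are admissible, so $Z_j=E_j\cap\{Gf<\delta\}$ is $s$-null. Moreover $\operatorname{Cap}(E_j\setminus Z_j)\le\delta^{-q}$.

Choose $\sigma$ with $\|G\sigma\|_p\le2\delta$ and put $\mu_j=\delta^{-q}\sigma$. Then
$$\|G\mu_j\|_p^p\le2^p\mu_j(M),\qquad \mu_j(M)\ge\operatorname{Cap}(E_j\setminus Z_j).$$
Let $Z=\bigcup Z_j$ and $\nu=\sum\mu_j$, which is a finite sum. Subadditivity of Cap gives $G\nu(x)\ge cP_{K\setminus Z}(x)$. By Lemma 1.2, $\phi_{\varepsilon\nu}(x)\ge(\varepsilon-C\varepsilon^p)G\nu(x)$. Take $\mu=\varepsilon\nu$ with a small fixed $\varepsilon$. □

**Proposition 2.3.** *There is a largest subsolution $w=w_K$. It is smooth, solves $Lw=w^p$, and satisfies*
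$$cP_K\le w\le C(1+P_K).$$

*Proof.* The construction is classical [14, 2]. Let $u>0$ be a smooth solution and $\phi$ a subsolution. Then $v=\phi/u$ satisfies $\operatorname{div}(u^2\nabla v)\ge u^{p+1}(v^p-v)$. Hence $\phi\le u$ on a relatively compact domain if this holds on its boundary.

Exhaust $\Omega$ by smooth open sets $\Omega_k\Subset\Omega_{k+1}$, and solve $Lu=u^p$ in $\Omega_k$ with boundary value $n$. Let $n\to\infty$ and then $k\to\infty$. The limits are monotone, and locally finite by Lemma 2.1. The resulting solution dominates every subsolution. The two bounds follow from Lemma 2.1 and from Lemma 2.2 with $s=1/\eta$. □

If $\operatorname{Cap}(K)>0$, then $\inf P_K>0$. In that case $w$ is comparable to $P_K$, with constants depending on $K$.

## 2.2. Upper bound for the flow

**Proposition 2.4.** *Every positive solution of* (2) *on $\Omega\times[0,T]$ with $U(0)=1$ satisfies $U\le C(1+t)^\eta(1+P_K)$.*

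*Proof.* Let $\phi=\max_t\,(1+t)^{-\eta}U$. Where $\phi>1$, the maximum is attained at some $t>0$. There $\partial_tU\ge\eta U/(1+t)$, and hence $LU\ge q(1+t)^\eta\phi^p$. Lemma A.1 gives $L\phi\ge\phi^p$ on $\{\phi>1\}$, so Lemma 2.1 applies. □

# 3. Removability and completeness

*Proof of Theorem 3* (i). Suppose $\operatorname{Cap}(K)=0$. By Proposition 2.4, any flow $U$ is bounded on $\Omega\times[0,T]$. Let $\tilde U$ be the flow on $M$, and take $\varphi$ from (F2) with $E=K$ and $r=r_0$. We have $|U-\tilde U|\le\tilde U^{1-p}|U^p-\tilde U^p|$, so Kato's inequality gives
$$\frac d{dt}\int|U^p-\tilde U^p|(1-\varphi)\le C\int|\Delta\varphi|+C\int|U^p-\tilde U^p|(1-\varphi).$$
Apply Gronwall's lemma and let $\varepsilon\to0$ to obtain $U=\tilde U$.

Suppose $\operatorname{Cap}(K)>0$. Lemma A.2 provides a flow $U\ge\theta w$, so it suffices to show that $P_K$ is unbounded on $\Omega$. If it were bounded, (4) would give $\gamma_j(y)\le Cr_j^{2\eta}$ for all $y\in\partial K$. Then $\operatorname{Cap}(\partial K)=0$ by (F5), and $\mathcal H^{m-1}(\partial K)=0$ by (F4). Such a set does not separate $M$. Hence $K=\partial K$, a contradiction. □

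*Proof of Theorem 3* (ii). Assume (W). Then $\operatorname{Cap}(K)>0$ and $\inf w>0$. A divergent curve of finite length in $w^{1/\eta}g_0$ therefore converges to some $y\in K$, and crosses $A_j(y)$ for all large $j$. By (4), the $j$-th crossing has length at least $c\gamma_j(y)^{1/(2\eta)}$, which contradicts (W). So $w$ is complete. For any conformal initial metric, Lemma A.2 gives a global flow $U\ge\theta w$. In the original time variable this says $g(t)\ge t\hat g$, where $\hat g$ is the largest conformal metric on $\Omega$ of scalar curvature $-1$.

Now assume that $\sum_j\gamma_j(y)^{1/(2\eta)}<\infty$ for some $y\in K$. By Proposition 2.4, it suffices to find a ray to $y$ in $\Omega$ along which $P_K^{1/(2\eta)}$ is integrable. For large $j$ put
$$K_j=K\cap B(y,r_{j-1}),\qquad \beta_j=\gamma_{j-1}(y)+2^{-j}.$$
Choose $f_j\ge0$ with $Gf_j\ge1$ on $K_j$ and $\int f_j^q\le Cr_j^{2\eta}\beta_j$.

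The set $E_j=\{Gf_j>\frac12\}$ has capacity at most $Cr_j^{2\eta}\beta_j$. By (F4), the directions of geodesic rays from $y$ which meet $E_j\cap A_j(y)$ have measure at most $C\beta_j^{(m-1)/(2\eta)}$. These numbers are summable. By the Borel–Cantelli lemma, almost every ray avoids $E_j\cap A_j(y)$ for all large $j$. In particular, it lies in $\Omega$ near $y$.

For $x\in A_j(y)\setminus E_j$, Lemma 1.3 gives
$$P_K(x)\le P_{K_j}(x)+P_{K\setminus K_j}(x)\le CG(f_j^q)(x)+Cr_j^{-2\eta}\hat\gamma_j(y).$$
Since $\frac1{2\eta}<\frac m{m-2}$, Minkowski's inequality (Jensen's for $m>4$) shows that
$$r_j^{1-m}\int_{A_j(y)}\big(G(f_j^q)+r_j^{-2\eta}\hat\gamma_j\big)^{1/(2\eta)}\le C\big(\beta_j^{1/(2\eta)}+\hat\gamma_j^{1/(2\eta)}\big).$$
The right side is summable by (3). Integrating in polar coordinates, we see that almost every ray has finite length near $y$. □

# 4. Uniqueness

## 4.1. The key idea

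Completeness of the individual time slices does not provide cutoff functions with controlled time derivatives. We therefore work with
$$V(t)=\int_0^tU(\tau)\,d\tau,\qquad LV=U^p-U(0)^p. \tag{5}$$
This function increases with $t$, so one cutoff function serves for all later times. The amount by which $V$ falls below a barrier $\Theta\phi_\mu$, maximised over time, satisfies an elliptic inequality. The next lemma shows that it vanishes. It turns completeness into a lower bound without any curvature assumption.

**Lemma 4.1.** *Let $\mu$ be a measure on $K$ and $h=G\mu$. Let $F$ be locally Lipschitz on $\Omega$ with $0\le F\le h$, and put $\Omega_+=\{F>0\}$. Let $u>0$ be smooth and complete. Assume one of the following.*

(a) *$\mu$ is $\frac2{m-2}$-admissible, $L_0F\ge0$, and $u\le h$ on $\Omega_+$.*

(b) *$\mu$ is $\frac2m$-admissible and $L_0F\ge u^p1_{\Omega_+}$.*

*Then $F\equiv0$.*

*Proof.* Put $\sigma=0$ in case (a) and $\sigma=u^p1_{\Omega_+}$ in case (b). On the $i$-th component of $\Omega$, let $\rho$ be $i$ plus the distance from a base point in the metric $u^{1/\eta}g_0$. By completeness, $\rho$ is proper. Let $\chi=\min\{1,(2-\rho/n)_+\}$ and $\zeta=\chi^5$. Then $\zeta$ has compact support in $\Omega$, increases to $1$ as $n\to\infty$, and satisfies
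$$|\nabla\zeta|\le\frac5n\,u^{1/(2\eta)}\chi^4,\qquad |\nabla\zeta|^2\le\frac{25}{n^2}(u^p\zeta^2+1). \tag{6}$$
The second bound follows from Young's inequality and $8q\ge10$. Write $Q(v,\psi)=\int(\nabla v\cdot\nabla\psi+\kappa_0v\psi)$, and extend $F$ by zero to $M$.

*Step 1: $S=h-F$ is the potential of a measure on $M$.* For $k>0$ put
$$h_k=\min\{h,k\},\qquad S_k=\min\{S,k\},\qquad F_k=h_k-S_k.$$
Then $h_k\in H^1(M)$ and $L_0h_k\le0$ on $M$. In $\Omega$ we have $-L_0S_k\ge\sigma1_{\{S<k\}}$. Also $0\le F_k\le k$ and $\{F_k>0\}\subset\Omega_+\cap\{S<k\}$. Hence
$$Q(S_k,\zeta^2F_k)\ge\int\sigma\zeta^2F_k,\qquad Q(h_k,\zeta^2F_k)\le Q(h_k,k)\le k\mu(M).$$
Since $Q(\zeta F_k,\zeta F_k)=Q(F_k,\zeta^2F_k)+\int F_k^2|\nabla\zeta|^2$, estimate (6) gives
$$Q(\zeta F_k,\zeta F_k)+\int\sigma\zeta^2F_k\le k\mu(M)+\frac{25k}{n^2}\int F_k(u^p\zeta^2+1).$$
In case (a) the last integral is bounded, because $u\le h\in L^p$ on $\Omega_+$. In case (b) its first term is absorbed on the left for large $n$. Thus $\zeta F_k$ is bounded in $H^1$, and $F_k\in H^1_0(\Omega)$.

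Let $0\le\psi\in C^\infty(M)$ and $\delta>0$. Split $\psi$ into
$$\psi_1=\min\{\psi,F_k/\delta\}\in H_0^1(\Omega),\qquad \psi_2=(\psi-F_k/\delta)_+.$$
Then $Q(S_k,\psi_1)\ge0$ and
$$Q(S_k,\psi_2)\ge-Q(F_k,\psi_2)\ge-\int_{\{0<F_k<\delta\psi\}}(\nabla F_k\cdot\nabla\psi+\kappa_0F_k\psi).$$
The last integral tends to zero with $\delta$. So $L_0S_k\le0$ on $M$. Letting $k\to\infty$ gives $S=G\nu$ almost everywhere, for a measure $\nu$ with $G\nu\le G\mu$. Consequently
$$|\nabla F|\le C\,I(\mu+\nu)\quad\text{almost everywhere in }\Omega. \tag{7}$$

*Step 2.* Testing the inequality for $F$ with $\zeta$ gives
$$\kappa_0\int F\zeta+\int\sigma\zeta\le\frac5n\int_{\Omega_+}|\nabla F|\,u^{1/(2\eta)}\chi^4. \tag{8}$$

In case (a), Lemma 1.1 and (3) show that for all $y\in M$
$$I(h^{1/(2\eta)})(y)\le C\sum_jr_j^{1-m}\int_{B(y,r_j)}h^{1/(2\eta)}\le C\,\mathcal W_{1/(2\eta)}\mu(y)\le C.$$
By (7) and Fubini's theorem, $\int|\nabla F|h^{1/(2\eta)}<\infty$. The right side of (8) therefore tends to zero, and $F=0$.

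In case (b), average $G\nu\le G\mu$ over $B(y,r_j)$. By (4) and Lemma 1.1, $a_j(\nu,y)\le C\hat a_j(\mu,y)$. Hence $\nu$ is $\frac2m$-admissible. By (F3) and (7), $\nabla F\in L^{(m+2)/m}(\Omega)$. Young's inequality bounds the right side of (8) by
$$\frac5n\int_{\Omega_+}\big(|\nabla F|^{(m+2)/m}+u^p\zeta\big).$$
Absorb the second term and let $n\to\infty$ to obtain $F=0$. □

## 4.2. The lower bound

We say that (H$_s$) holds if $\operatorname{Cap}(K)>0$ and there is $c>0$ such that $P_{K\setminus Z}\ge cP_K$ on $\Omega$ for all $s$-null sets $Z$. Conditions (W) and (D$_s$) together imply (H$_s$).

**Proposition 4.2.** *Let $U$ be a positive solution of* (2) *on $\Omega\times[0,T]$. Assume one of the following.*

(a) (H$_{2/(m-2)}$) *holds, $0<t_0<T$, and $V(t_0)$ is complete.*

(b) (H$_{2/m}$) *holds, $0\le t_0<T$, and $U(t_0)$ is complete.*

*Then $V(t)\ge c\,\Theta(t-t_0)\,w$ for $t\in[t_0,T]$, with $c>0$ independent of $t_0$.*

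*Proof.* Let $\mu$ be a measure on $K$, admissible for the relevant exponent. Put $\tilde V=V$ in case (a) and $\tilde V=V-V(t_0)$ in case (b). Define
$$F=\max_{t\in[t_0,T]}\big(\Theta(t-t_0)\phi_\mu-\tilde V(t)\big)_+.$$
Then $0\le F\le\Theta(T)G\mu$. Where $F>0$, we have $\phi_\mu>0$ and the maximum is attained at some $t>t_0$. At that time $\theta(t-t_0)\phi_\mu\ge U(t)$, so
$$L_0\big(\Theta(t-t_0)\phi_\mu\big)=\theta(t-t_0)^p(G\mu)^p\ge U(t)^p.$$
We now use (5) and Lemma A.1.

In case (a), $L_0\tilde V\le U^p$, so $L_0F\ge0$. Moreover $V(t_0)\le V(t)\le\Theta(T)G\mu$ on $\{F>0\}$.

In case (b), $L_0\tilde V\le U^p-U(t_0)^p$, so $L_0F\ge U(t_0)^p1_{\{F>0\}}$.

Lemma 4.1 applies to the measure $\Theta(T)\mu$, with $u=V(t_0)$ or $u=U(t_0)$ respectively. It gives $F=0$. Thus $V(t)\ge\Theta(t-t_0)\phi_\mu$ for every admissible $\mu$. The claim follows from Lemma 2.2, (H$_s$) and Proposition 2.3. □

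## 4.3. Comparison

In this subsection $\operatorname{Cap}(K)>0$, so that $w>0$.

**Lemma 4.3.** *If $\phi$ is locally Lipschitz, $L\phi\le\phi^p$ and $\phi\ge cw$ for some $c>0$, then $\phi\ge w$.*

*Proof.* Put $\hat\Delta v=w^{-p-1}\operatorname{div}(w^2\nabla v)$. Then $L(wv)=w^p(\hat\Delta v+v)$. Let $v=\phi/w$ and $z=(1-v)_+$. Since $v\ge c$, there is $\varepsilon>0$ with $v-v^p\ge\varepsilon z$ on $\{v<1\}$. Hence $\hat\Delta z\ge\varepsilon z$. For $k\ge\max\{1,2^p/\varepsilon\}$,
$$\hat\Delta z^k\ge k\varepsilon z^k\ge(1+z^k)^p-(1+z^k).$$
So $w(1+z^k)$ is a subsolution. Maximality of $w$ forces $z=0$. □

**Proposition 4.4.** *Let $U_1,U_2$ be positive solutions of* (2) *on $\Omega\times[0,T]$ with the same initial datum. If $V_2\ge c\Theta w$ for some $c>0$, then $V_1\le V_2$.*

*Proof.* Let $X=V_1-V_2$. For $\varepsilon>0$ put $\phi=\max_tX/\Theta(t+\varepsilon)\ge0$. Where $\phi>0$, a maximising time is positive. At that time $U_1-U_2\ge\phi\,\theta(t+\varepsilon)$, so
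$$LX=U_1^p-U_2^p\ge(U_1-U_2)^p\ge\phi^p\,\Theta(t+\varepsilon).$$
By Lemma A.1, $\phi$ is a subsolution, and therefore $\phi\le w$. Letting $\varepsilon\to0$ gives $X\le\Theta w$.

For $\lambda\ge0$ put $Y_\lambda=V_2-\lambda X$. Convexity of $a\mapsto a_+^p$ gives
$$LY_\lambda\le(1+\lambda)U_2^p-\lambda U_1^p\le(\partial_tY_\lambda)_+^p.$$
We claim that $Y_\lambda\ge c'\Theta w$ with $c'>0$ implies $Y_\lambda\ge\Theta w$. Let $\psi=\min_{0<t\le T}Y_\lambda/\Theta$. As $t\to0$ we have $Y_\lambda\sim tU_2(0)$ and $\Theta=o(t)$. So the minimum is attained, locally uniformly away from $t=0$. At a minimising time $\partial_tY_\lambda\le\psi\theta$, hence $LY_\lambda\le\psi^p\Theta$. Lemma A.1 gives $L\psi\le\psi^p$, and Lemma 4.3 proves the claim.

The claim applies to $\lambda=0$. If $Y_\lambda\ge\Theta w$, then $Y_{\lambda+1/2}\ge\frac12\Theta w$, so it applies again. By induction $V_2-\lambda X\ge0$ for arbitrarily large $\lambda$. Hence $X\le0$. □

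*Proof of sufficiency in Theorem 3* (iii). Let $U$ be instantaneously complete. If $m\ge4$, then $\frac1{2\eta}\le1$. Along any divergent curve, Jensen's inequality gives
$$\int V(t_0)^{1/(2\eta)}ds\ge t_0^{1/(2\eta)-1}\int_0^{t_0}\!\!\int U(t)^{1/(2\eta)}ds\,dt=\infty.$$
So Proposition 4.2 (a) applies for every $t_0>0$. If $m=3$, we use part (b) instead. For the class of flows in the Remark, part (a) applies also when $m=3$.

Letting $t_0\to0$ gives $V\ge c\Theta w$. By Proposition 4.4, two such flows with the same initial datum have the same time integral. Therefore they coincide. □

*Proof of Corollary 4.* By (F4), $\gamma_j\ge c$ on $K$, so (W) holds. Let $y\in K$ and $r\le r_0$. Frostman's lemma gives a measure $\sigma$ on $K\cap B(y,r)$ of mass at least $cr^n$, with $\sigma(B(z,\rho))\le\rho^n$ for all balls. This measure is $s$-admissible for every $s$.

If $Z$ is $s$-null, then $\sigma(Z)=0$. Hence $\mathcal H^n_\infty((K\cap B(y,r))\setminus Z)\ge cr^n$, and this set has capacity at least $cr^{2\eta}$. It follows that
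$$P_{K\setminus Z}(x)\ge c\,d(x,K)^{-2\eta}\ge cP_K(x).$$
So (H$_s$) holds for all $s$, and uniqueness follows as above. If the initial metric is complete, Proposition 4.2 (b) with $t_0=0$ applies to every flow. □

# 5. Non-uniqueness

In this section $s=\frac2{m-2}=\frac1{2\eta}$. We first show that an $s$-null set can be pushed to infinite distance by a potential of finite energy, apart from an exceptional set of small capacity.

**Lemma 5.1.** *Let $E$ be compact and $s$-null, and let $\varepsilon>0$. There are an open set $O$ with $\operatorname{Cap}(O)<\varepsilon$ and a measure $\nu$ on $E$ such that*
$$G\nu\in L^p,\qquad \phi_\nu\ge\tfrac12G\nu\ \text{ on }M\setminus E,\qquad \mathcal W_s\nu=\infty\ \text{ on }E\setminus O.$$

*Proof.* For each $j$ choose a continuous partition of unity $(\psi_{ji})_i$ with supports of diameter less than $r_j$, such that every ball of radius $2r_j$ meets a bounded number of them. Put
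$$\mathcal E_N(\nu)=\frac1{1+s}\sum_{j\le N}\frac1{r_j}\sum_i\nu(\psi_{ji})^{1+s}.$$
Then $\int\mathcal W_s\nu\,d\nu\le C\sup_N\mathcal E_N(\nu)$.

Fix $\Lambda\ge1$. Among measures on $E$, minimise
$$J(\nu)=\frac\Lambda p\|G\nu\|_p^p+\mathcal E_N(\nu)-\nu(E).$$
This functional is coercive and weakly lower semicontinuous, so a minimiser $\nu$ exists. Its first variation is $H_1+H_2-1$, where
$$H_1=\Lambda\, G((G\nu)^{p-1}),\qquad H_2=\sum_{j\le N}\frac1{r_j}\sum_i\nu(\psi_{ji})^s\psi_{ji}\le\mathcal W_s\nu.$$
Vary $\nu$ by adding measures $\sigma$ on $E$ with $G\sigma\in L^p$. By (F1), $H_1+H_2\ge1$ on $E$ outside a set of capacity zero. Varying by $-\nu|_Y$ gives $\int_YH_1\,d\nu\le\nu(Y)$. Hence
$$\Lambda\|G(\nu|_Y)\|_p^p\le\nu(Y)\qquad\text{for all Borel sets }Y. \tag{9}$$
In particular $\operatorname{Cap}(\{H_1\ge\frac12\})\le(2\Lambda)^q\nu(E)$. So $\mathcal W_s\nu\ge\frac12$ on $E$ outside a set of at most this capacity.

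Next, $\nu(E)\to0$ as $N\to\infty$. Indeed, $J(\nu)\le0$ bounds both $\nu(E)$ and $\mathcal E_N(\nu)$ independently of $N$. Any weak limit $\nu_\infty$ therefore satisfies $\int\mathcal W_s\nu_\infty\,d\nu_\infty<\infty$, and it vanishes by (F3).

For $n\ge1$ let $\nu_n$ be a minimiser with $\Lambda=2^{np}$. Choose $N$ so large that $\nu_n(E)\le2^{-n}$ and the exceptional set has capacity less than $2^{-n-1}\varepsilon$. Let $O$ be an open set of capacity less than $\varepsilon$ containing all the exceptional sets, and let $\nu=\sum_n\nu_n$.

For $y\in E\setminus O$ we have $\sum_ja_j(\nu_n,y)^s\ge\frac12$ for every $n$. The $j$-th term tends to zero as $n\to\infty$ and is at most $a_j(\nu,y)^s$. By dominated convergence, $\mathcal W_s\nu(y)$ cannot be finite.

Finally, (9) and Minkowski's inequality give $\|G(\nu|_Y)\|_p^p\le\nu(Y)$. By Lemma 1.2, $G((G\nu)^p)\le CG\nu$ off $E$. A small multiple of $\nu$ has all the required properties. □

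**Proposition 5.2.** *Suppose that* (W) *holds and* (D$_s$) *fails. Then there is a smooth complete function $\phi$ with $\inf\phi>0$ and*
$$\phi^p\le L\phi\le C(1+\phi^p),\qquad \sup_\Omega\frac{w}{1+\phi}=\infty.$$

*Proof.* *Step 1: splitting $K$.* Take a ball $B$ and an $s$-null set $Z$ violating (D$_s$). By (F1), there are $f\ge0$ and a ball $B'$ with $\overline{B'}\subset B$ such that
$$Gf>1\ \text{ on }(K\cap B)\setminus Z,\qquad \int f^q<\operatorname{Cap}(K\cap B'). \tag{10}$$
The set $E=K\cap\overline{B'}\cap\{Gf\le1\}$ is compact and contained in $Z$. Apply Lemma 5.1 to $E$ with $\varepsilon$ small. We may assume that $O$ meets $K$. We may also enlarge $f$ so that $Gf\ge1$ on $O$ while (10) still holds.

Put $E'=E\setminus O$ and $K'=K\setminus E'$. Then $Gf\ge1$ on $K'\cap B'$. By (10), the set $E''=K\cap B'\cap\{Gf<1\}$ has positive capacity. It is contained in $E'$.

*Step 2: the function $\phi$.* Let $K_n=\{y\in K:d(y,E')\ge1/n\}$. The maximal solutions $w_{K_n}$ increase on $\Omega$ to a smooth solution $w'$. By Proposition 2.3,
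$$cP_{K_n}\le w'\le C(1+P_{K'})\qquad\text{for all }n.$$
Every point of $K'$ has a neighbourhood in which $K$ agrees with some $K_n$. By (W), $\operatorname{Cap}(K_n)>0$ for large $n$, so $\inf w'>0$.

Put $\phi=\frac12(w'+\phi_\nu)$. Convexity gives $L\phi\ge\phi^p$. The bound $G\nu\le2\phi_\nu$ gives $L\phi\le C(1+\phi^p)$. A divergent curve of finite length in $\phi^{1/\eta}g_0$ would converge to some $y\in K$. By (4), this contradicts (W) if $y\in K'$, and it contradicts $\mathcal W_s\nu(y)=\infty$ if $y\in E'$. Hence $\phi$ is complete.

*Step 3: $\phi$ is not comparable to $w$.* Suppose that $w\le C(1+\phi)$. Then
$$P_K\le C(1+P_{K'}+G\nu)\quad\text{on }\Omega. \tag{11}$$
Let $\sigma=\nu+(1+f^q)\,dx$. By (F5) there is $y\in E''$ with
$$\sum_j\gamma_j(y)^{1/\eta}=\infty,\qquad \mathcal W_{1/\eta}\sigma(y)<\infty. \tag{12}$$
Write $Gf(y)=1-2\delta$. The averages of the potential $Gf$ over $B(y,r)$ tend to $Gf(y)$ as $r\to0$. So for large $j$, the inequality $Gf\le1-\delta$ holds on a fraction at least $\delta/2$ of $B(y,r_j)$. Almost all of these points lie in $\Omega$. Indeed, those in $K$ belong to $E$, which has volume zero.

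By Lemma 1.1 and Chebyshev's inequality, one such point $x\in\Omega$ satisfies $G\sigma(x)\le Cr_j^{-2\eta}\hat a_j(\sigma,y)$. By Lemma 1.3,
$$P_{K'}(x)\le P_{K'\cap B'}(x)+P_{M\setminus B'}(x)\le CG(f^q)(x)+C\le CG\sigma(x).$$
Now (4) and (11) give $\gamma_j(y)\le C\hat a_j(\sigma,y)$ for all large $j$. In view of (3), this contradicts (12). □

*Proof of necessity in Theorem 3* (iii). Let $\phi$ be as in Proposition 5.2. Lemma A.2 gives global flows $U_1,U_2$ with initial datum $1$ and
$$\theta\phi\le U_1\le C(1+t)^\eta(1+\phi),\qquad U_2\ge\theta w.$$
Both are instantaneously complete, and they differ at every positive time. □

*Remark.* The same argument works with initial datum $\phi$. Thus uniqueness can fail even for complete flows starting from a complete metric whose scalar curvature lies between two negative constants.

*Proof of Corollary 6.* Up to scaling, the metrics in question correspond to complete solutions $u$ of $Lu=u^p$. Section 3 shows that $w$ is complete under (W). It also shows that no $u\le C(1+P_K)$ is complete if (W) fails. By Lemma 2.1, this proves the existence criterion.

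Assume (W) and (D$_s$), and let $u$ be a complete solution. Proposition 4.2 (a), applied to the flow $\theta(t+1)u$, gives $u\ge cw$. Hence $u=w$ by Lemma 4.3.

If (D$_s$) fails, take $\phi$ from Proposition 5.2. For large $\Lambda$, the function $\Lambda(1+\phi)$ is a supersolution. Between it and $\phi$ lies a solution, which is complete and different from $w$. □

*Verification of Example 1.* For the natural probability measure $\mu$ on $K$, the quantity $a_j(\mu,y)$ is comparable to $(j+1)^{-2\eta}$, uniformly in $y\in K$. So $\mu$ is $\frac1\eta$-admissible. Let $B$ be a ball and $Gf\ge1$ on $K\cap B$. By (F3),
$$\mu(B)\le\|f\|_q\|G(\mu|_B)\|_p\le C\|f\|_q\,\mu(B)^{1/p}.$$
Thus $\gamma_j(y)\ge c(j+1)^{-2\eta}$, and (W) holds.

On the other hand, $K$ can be partitioned into at most $C((j+1)/r_j)^{2\eta}$ Borel sets of diameter less than $r_j$. For any probability measure $\sigma$ on $K$, Jensen's inequality then gives $\int a_j(\sigma,y)^s\,d\sigma(y)\ge c/(j+1)$. Hence $K$ itself is $s$-null, and (D$_s$) fails with $Z=K$. □

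# A. Appendix

**Lemma A.1.** *Let $\Phi(x,t)$ and its first two spatial derivatives be continuous for $x\in\Omega$ and $t$ in a compact interval. Put $\phi=\max_t\Phi(\cdot,t)$. Let $f\in L^\infty_{\rm loc}$, and let $\omega\subset\Omega$ be open. Suppose that for almost every $x\in\omega$ some maximising time satisfies $\Delta\Phi(x,t)\ge f(x)$. Then $\phi$ is locally Lipschitz and $\Delta\phi\ge f$ in $\omega$. The same holds for $\phi_+$ if the condition is imposed only where $\phi>0$ and $f\le0$ elsewhere.*

*Proof.* The functions $\phi$ and $\phi_+$ are locally semiconvex. Hence they are twice differentiable almost everywhere, and the singular parts of their Laplacians are nonnegative. At a point of twice differentiability, the function is touched from below by $\Phi(\cdot,t)$ or by $0$. This bounds the absolutely continuous part. □

**Lemma A.2.** *Let $U_0$ and $\phi$ be smooth and positive on $\Omega$, with $L\phi\ge\phi^p$. Then* (2) *has a smooth positive solution on $\Omega\times[0,\infty[$ with $U(0)=U_0$ and $U\ge\theta\phi$. If also $U_0\le1+\phi$ and $L\phi\le C(1+\phi^p)$, then this solution satisfies $U\le C'(1+t)^\eta(1+\phi)$.*

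*Proof.* We use an exhaustion, as in [19]. On smooth open sets $\Omega_k\Subset\Omega$, solve (2) with initial datum $U_0$ and lateral datum $U_0+\theta\phi$. A small positive solution of $L_0\psi=0$ on $\overline{\Omega_k}$ is a lower barrier. Solutions of $(b^p)'=\kappa_0b$ are upper barriers on bounded time intervals. So the problem is uniformly parabolic on such intervals and has a global solution $U_k$, by [12].

Comparison gives $U_k\ge\theta\phi$. Under the additional hypotheses, $L(1+\phi)\le C(1+\phi)^p$. Then $2(1+\lambda t)^\eta(1+\phi)$ is an upper barrier for large $\lambda$, which gives the stated upper bound.

It remains to bound $U_k$ locally, uniformly in $k$. In a coordinate ball $\{|x|<1\}\Subset\Omega$ put
$$\psi_-=(1-|x|^2)^3,\qquad \psi_+=(1-|x|^2)^{-2\eta}.$$
Then $L\psi_-\ge-C\psi_-^p$, because $L\psi_->0$ near the boundary. Also $L\psi_+\le C\psi_+^p$, because $2\eta p=2\eta+2$. For small $\varepsilon$ and large $\lambda$, comparison gives
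$$\varepsilon(1-\lambda t)_+^\eta\,\psi_-\le U_k\le\varepsilon^{-1}(1+\lambda t)^\eta\,\psi_+.$$
Together with $U_k\ge\theta\phi$, this bounds $U_k$ from above and away from zero on compact subsets of $\Omega\times[0,\infty[$. By interior parabolic estimates, a subsequence converges smoothly to the required solution. □
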